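# Normal Generation, Homology Cobordism and Families of Flat Connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** The weight of a group is the least number of elements that normally generate it. For every $N$, we find a class in the homology cobordism group all of whose representatives have a prime summand with fundamental group of weight greater than $N$. Thus homology spheres of bounded weight do not generate the homology cobordism group. Along the way we construct finitely presented perfect groups of arbitrarily large weight, which answers Wiegold's problem in a strong form.

## 1. Introduction

Gauge theory and Floer theory have shown that the homology cobordism group $\Theta^3_{\mathbb Z}$ is large. It has a subgroup $\mathbb Z^\infty$ [Fur90], [FS90], and even a summand $\mathbb Z^\infty$ [DHST23]. Karakurt and Şavk found two further families generating such summands [KS22]. All these families consist of Brieskorn spheres, and one would like to know how complicated a generating set has to be. The following is known.

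**Theorem 1.1** ([HHSZ22], [MNT26]). *The quotient of $\Theta^3_{\mathbb Z}$ by the subgroup generated by Seifert fibered spheres is not finitely generated. Graph homology spheres do not generate $\Theta^3_{\mathbb Z}$.*

We measure complexity by the fundamental group. The *weight* $\operatorname{wt}(\Gamma)$ of a group $\Gamma$ is the least number of elements that normally generate it, and the weight of a manifold is that of its fundamental group. A Dehn surgery on an $N$-component link in $S^3$ has weight at most $N$, and so does a manifold of Heegaard genus $N$. The examples behind Theorem 1.1 are surgeries on knots, so they have weight one.

Lower bounds for the weight of a perfect group are scarce. Wiegold asked whether every finitely generated perfect group is normally generated by one element [Kou, Problem 5.52]. Chen and Lodha recently gave counterexamples, among them groups of homology spheres [CL25]. As far as we know, no example of weight greater than two was known.

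Daemi, Liu and Miller Eismeier proved that the Dehn surgery number of homology spheres is unbounded [DLM26]. Their invariant already grows along connected sums of the Poincaré sphere, so it does not constrain generating sets.

We show that large weight occurs, and that it can be forced by the homology cobordism class.

**Theorem 1.2.** *For every $N\ge1$ there is a homology sphere $Y_N$ such that every homology sphere homology cobordant to $Y_N$ has a prime summand of weight greater than $N$.*

*Moreover, let $\Theta_N\subset\Theta^3_{\mathbb Z}$ be the subgroup generated by all of the following:*

1. *homology spheres of weight at most $N$;*
2. *Seifert fibered homology spheres;*
3. *homology spheres with finitely many conjugacy classes of $SU(2)$-representations.*

*Then $[Y_N]\notin\Theta_N$, and $\Theta^3_{\mathbb Z}/\Theta_N$ is not finitely generated.*

The subgroup $\Theta_N$ contains all homology spheres obtained by surgery on links with at most $N$ components. For knots, the generation question was raised in [HHSZ22].

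The algebraic part of the proof is elementary and gives the following.

**Theorem 1.3.** *For every $N$ there is a finitely presented perfect group of weight greater than $N$.*

The argument has three steps.

1. We find a finitely generated perfect group inside the gauge group of an $SO(3)$-bundle with $w_3^k\neq0$. This gives a family of representations that forces large weight.
2. We realize a presentation of such a group by a homology ball $\Delta$ with very positive framings. Using perturbed instantons, we show that the family extends over any closed $Z\supset\Delta$ with $H^1(Z;\mathbb Z/2)=0$ along a cycle dual to $w_3^{b^+(Z)}$.
3. We build $Z$ from a homology cobordism, and conclude that the other end also carries a large family of representations.

Several ingredients come from earlier work. Topological methods for equations in compact groups go back to Gerstenhaber and Rothaus [GR62]; see also [KT17]. Our perturbations are those of Floer, in the form given by Braam and Donaldson [BD95]. The obstruction bundle $H^+\otimes\mathfrak{su}(2)$ appears in [Don86], and the relation between $w_3$ and $b^+$ underlies [DLM26]. That representations can be forced to extend over definite cobordisms was found by Taubes [Tau87] and developed in [Dae20] and [NST24]. In particular, Daemi showed that some Seifert fibered spheres are not homology cobordant to any homology sphere with nondegenerate flat connections.

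**Corollary 1.4.** *There are hyperbolic homology spheres of arbitrarily large weight.*

*Proof.* The class $[Y_N]$ has a hyperbolic representative [Mye83], and hyperbolic manifolds are prime. ∎

**Corollary 1.5.** *For every $k$ there is a homology sphere which bounds a homology ball, but whose simply connected smooth fillings all have $b^+>k$ and $b^->k$.*

*Proof.* Take the boundary of $\Delta\natural(-\Delta)$, with $\Delta$ as in Section 4.1. This ball has no $3$-handles, so gluing it to a simply connected filling gives a closed simply connected manifold $Z$. No nontrivial representation extends over $Z$. Apply Theorem 4.4 and (2.1) to $Z$ and to $-Z$. ∎

*Remark 1.6.* We do not prove that $[Y_N]$ has infinite order modulo $\Theta_N$.

### Organization

Section 2 contains the group theory. Section 3 collects the facts about Euler classes and perturbed instantons that we need. In Section 4 we prove the extension theorem, and then Theorems 1.2 and 1.3.

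## 2. Perfect Groups and Their Representations

### 2.1. The Parameter Space

Write $\mathbb F=\mathbb Z/2$. We identify $SU(2)$ with the unit quaternions and $\mathfrak{su}(2)$ with $\mathbb R^3$, and we use the Euclidean norm on both. Let $V\subset SO(3)$ be the four-group, acting by conjugation by $1,\mathbf i,\mathbf j,\mathbf k$.

Fix $k\ge1$ and put $J=S^{2k}\times S^{2k}$. Let two generators of $V$ act antipodally on the first and on the second factor respectively. Set
$$B=J/V,\qquad E=J\times_V\mathbb R^3,\qquad w=w_3(E).$$
Then $H^*(B;\mathbb F)=\mathbb F[a,b]/(a^{2k+1},b^{2k+1})$. Since $\mathbb R^3$ is the sum of the three nontrivial characters of $V$, we have $w=ab(a+b)$. The monomial $a^{2k}b^k$ occurs in $w^k$, so
$$w^k\ne0.\tag{2.1}$$

Let $\mathcal G$ be the group of smooth $V$-equivariant maps $J\to SU(2)$. An *exponential* is an element $\exp\xi\in\mathcal G$, where $\xi$ is a section of $E$.

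### 2.2. The Level of a Perfect Group

Let $\Gamma$ be a finitely generated perfect group, and let $R^*(\Gamma)$ be the space of nontrivial homomorphisms $\Gamma\to SU(2)$. Each of them has nonabelian image.

The trivial homomorphism is isolated. Indeed, each generator is a product of commutators. So if all generators are sent within $\epsilon$ of $1$, then they are sent within $C\epsilon^2$ of $1$.

**Definition 2.1.** The *level* $\operatorname{lev}(\Gamma)$ is the least $N\geq 0$ for which there is a continuous $V$-equivariant map $R^*(\Gamma)\to(\mathbb R^3)^N\setminus\{0\}$.

**Lemma 2.2.** *The level has the following properties.*

1. $\operatorname{lev}(\Gamma)\le\operatorname{wt}(\Gamma)$.
2. $\operatorname{lev}(\Gamma_1*\Gamma_2)\le\max\{\operatorname{lev}(\Gamma_1),\operatorname{lev}(\Gamma_2)\}$.
3. *If $Y$ is a homology sphere as in (2) or (3) of Theorem 1.2, then $\operatorname{lev}(\pi_1Y)\le1$.*

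*Proof.* (1) Suppose $\gamma_1,\dots,\gamma_N$ normally generate $\Gamma$. Send $\rho$ to $(\operatorname{Im}\rho(\gamma_i))_i$. If this vector vanishes, then $\rho$ has central image, so it is trivial.

(2) The space $R^*(\Gamma_1*\Gamma_2)$ splits into two invariant open sets, according to whether the restriction to $\Gamma_1$ is nontrivial. These map equivariantly to $R^*(\Gamma_1)$ and $R^*(\Gamma_2)$ respectively.

(3) In both cases there is a finite generating set whose traces take finitely many values on $R^*$. For a Seifert fibered sphere, take the regular and singular fibers: the regular fiber is central, so it goes to $\pm1$, and each singular fiber is a root of it. Prescribing the traces partitions $R^*$ into invariant open sets. On each of them some fixed generator is noncentral, and we take its imaginary part. ∎

### 2.3. A Perfect Subgroup of the Gauge Group

**Proposition 2.3.** *There are finitely many exponentials generating a perfect subgroup $\Gamma\subset\mathcal G$ such that evaluation at each $j\in J$ is nontrivial on $\Gamma$.*

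*Proof.* Let $\sigma_1,\sigma_2$ generate the binary icosahedral group in $SU(2)$. This group is perfect. So for $c=1,2$ there is a word $\omega_c$ in two letters, equal to the $c$-th letter modulo commutators, with $\omega_c(\sigma_1,\sigma_2)=1$.

Cover $B$ by finitely many open sets $U_i$, each with closure contained in an open ball. Over each ball choose a sheet of $J\to B$, so that elements of $\mathcal G$ become maps to $SU(2)$ there. Using cutoff functions, choose exponentials $h_{i1},h_{i2}$ that equal $\sigma_1,\sigma_2$ on $U_i$.

For $u\in\mathcal G$ supported in $U_i$, put $h_{ic}^u=uh_{ic}u^{-1}$. The element $\omega_c(h_{i1},h_{i2})$ equals $1$ on $U_i$, so it commutes with $u$. Hence
$$\omega_c(h^u_{i1},h^u_{i2})=\omega_c(h_{i1},h_{i2}).\tag{2.2}$$

We claim that every exponential is a finite product of elements of the form $h^u_{ic}h_{ic}^{-1}$. Writing $[u,\sigma]=u\sigma u^{-1}\sigma^{-1}$, consider the map
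$$SU(2)^2\to SU(2),\qquad(u_1,u_2)\mapsto[u_1,\sigma_1][u_2,\sigma_2].$$
Its derivative at $(1,1)$ is $(\xi_1,\xi_2)\mapsto\sum_c(1-\operatorname{Ad}\sigma_c)\xi_c$. This is onto, because $\sigma_1$ and $\sigma_2$ have different axes. So the map has a smooth local right inverse sending $1$ to $(1,1)$.

Applying this inverse pointwise, we see that every element supported in $U_i$ and uniformly close to $1$ equals $[u_1,h_{i1}][u_2,h_{i2}]$, with $u_1,u_2$ supported in $U_i$. Now write $\exp\xi=\prod_l\exp(\psi_l\xi)$, where $\{\psi_l\}$ is a finite partition of unity by uniformly small functions, each supported in some $U_i$. The claim follows.

Apply the claim to each $h_{ic}$. Only finitely many pairs $(i,u)$ occur in the resulting products. Let $\Gamma$ be generated by all the $h_{ic}$, together with $h^u_{i1}$ and $h^u_{i2}$ for these pairs. These generators are exponentials.

By (2.2), the elements $h^u_{ic}$ and $h_{ic}$ agree in the abelianization of $\Gamma$. The product expressions then show that every $h_{ic}$ vanishes there. So $\Gamma$ is perfect. Its evaluation at any point contains a binary icosahedral group. ∎

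### 2.4. Presentations with Small Relators

Next we join this family of representations to the trivial one through tuples that almost satisfy the relations.

**Proposition 2.4.** *There are a perfect group $G=\langle x_1,\dots,x_g\mid r_1,\dots,r_g\rangle$ and a smooth $V$-equivariant map $x\colon[0,1]\times J\to SU(2)^g$ such that:*

1. *$x(0,j)=(1,\dots,1)$ for all $j$;*
2. *$x(1,j)$ defines a nontrivial representation $\rho_j$ of $G$ for all $j$;*
3. *$\sum_i|r_i(x(s,j))-1|^2\le\frac18$ for all $s$ and $j$.*

*Proof.* Let $x_1,\dots,x_p$ be the generators from Proposition 2.3. They satisfy relations $q_1,\dots,q_p$ with $q_i\equiv x_i$ modulo commutators. Choose paths $x_i(s)$ in $\mathcal G$ from $1$ to $x_i$ that are constant for $s\le\frac12$. Then $\lambda_i(s)=q_i(x(s))$ is a loop in $\mathcal G$ based at $1$.

Replace the constant half of $x_i(s)$ by a loop in the class $-[\lambda_i]$. In $\pi_1\mathcal G$, pointwise multiplication induces the group law, which is abelian. Since $q_i\equiv x_i$, the new loops $\lambda_i$ are null-homotopic.

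Choose smooth based homotopies $\lambda_i(s,\tau)$ with $\lambda_i(s,0)=1$ and $\lambda_i(s,1)=\lambda_i(s)$. For $1\le l\le m$, set
$$y_{il}(s)=\lambda_i\big(s,\tfrac{l-1}m\big)^{-1}\lambda_i\big(s,\tfrac lm\big).$$
Take the generators $x_i$ and $y_{il}$, and the relators $q_i\,(y_{i1}\cdots y_{im})^{-1}$ and $y_{il}$. This is a balanced presentation of the perfect group $\langle x_i\mid q_i\rangle$. Properties (1) and (2) hold because $y_{il}(0)=y_{il}(1)=1$.

Along the path, the relators of the first kind equal $1$. The other $pm$ relators are within $C/m$ of $1$, with $C$ independent of $m$. So (3) holds for large $m$. ∎

## 3. Euler Classes and Perturbed Instantons

From now on, $3$- and $4$-manifolds are smooth, connected and oriented.

### 3.1. Euler Classes of Fredholm Sections

Let $\pi\colon\mathcal X\to B$ be a smooth map from a Hilbert manifold. Let $\Phi$ be a Fredholm section of a Hilbert bundle over $\mathcal X$, of index $\dim B-d$, and let $\mathcal M$ be a compact open subset of $\Phi^{-1}(0)$.

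A small generic finite-rank perturbation replaces $\mathcal M$ by a closed manifold in any prescribed neighborhood of $\mathcal M$. Its image in $B$ is dual to a class
$$e(\mathcal M)\in H^d(B;\mathbb F).$$
See [CMS03] for this construction. The class is additive under disjoint unions, and it is invariant under homotopies with compact zero set. Two further properties follow directly from the definition.

**(E1)** If $\pi^*E^{\oplus N}$ has a nowhere zero section over $\mathcal M$, and hence near $\mathcal M$, then $w^Ne(\mathcal M)=0$.

**(E2)** If $d=0$ and $\pi(\mathcal M)\ne B$, then $e(\mathcal M)=0$, since $B$ is connected.

**Lemma 3.1.** *Suppose that $\mathcal X=J\times_V\mathcal Y$, and that $\Phi$ is induced by an equivariant Fredholm section over $\mathcal Y$ with compact zero set. Suppose that $\mathcal Y$ has exactly one fixed point $\theta$, that $\theta$ is a zero, and that the linearization there is $D\otimes\mathbb R^3$ for a real operator $D$ of index $-m\le0$. Then $e(\Phi^{-1}(0))=w^m$.*

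*Proof.* Choose a finite-dimensional representation $O$ of $V$, and an equivariant bundle map $\psi$ from $\mathcal Y\times O$ to the target bundle that spans the cokernels along the zero set. Near that set, the equation $\Phi(y)+\psi_y(v)=0$ defines a finite-dimensional $V$-manifold $U\subset\mathcal Y\times O$.

Pull back the equivariant Thom class of $O$ to $U$ and integrate over $U$. This gives an element of $H^*(BV;\mathbb F)=\mathbb F[a,b]$ whose restriction to $B$ is $e(\Phi^{-1}(0))$.

The target fiber at $\theta$ has no nonzero invariant vector. So $U^V$ is a neighborhood of the origin in $\{\theta\}\times O^V$. Let $Q$ be its normal representation. By the localization formula [AP93], the integral equals the quotient of the mod $2$ Euler classes of $O/O^V$ and $Q$. The virtual representation $O/O^V-Q$ is minus the index at $\theta$, which is $m$ copies of $\mathbb R^3$. So the integral is $(ab(a+b))^m$. ∎

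### 3.2. Holonomy Perturbations

We normalize the Chern–Simons functional so that $\nabla\mathrm{cs}(A)=*F_A$. It is then defined modulo $2\pi^2$, and $\mathrm{cs}(\mathbf i\eta)=\frac12\int\eta\wedge d\eta$ for a real $1$-form $\eta$. We write $\theta$ for the product connection on any manifold.

Fix a nonnegative $2$-form $\nu$ of integral one, supported in the interior of $D^2$. For a connection on $T=S^1\times D^2$ and an integer $n\geq1$, put
$$f(A)=\frac1n\int_{z\in D^2}\big|\operatorname{hol}_{S^1\times z}(A)-1\big|^2\,\nu.$$
This function is gauge invariant, and $0\le f\le4/n$. The form $*\nabla f$ is $\nu$ times a real multiple of the imaginary part of the holonomy [BD95].

Let $X$ be a Riemannian $4$-manifold with $b_1=0$ and with cylindrical ends modeled on homology spheres. A *tube* is an isometric copy of $[-1,\infty)\times T$ which eventually runs along an end. Suppose $X$ has disjoint tubes, at most one for each end, with corresponding functions $f_i$. Fix a smooth nondecreasing function $\chi(t)$ equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Define
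$$\widehat F_A=F_A+\chi(t)\sum_i*_3\nabla f_i(A_t),\qquad\mathcal E(A)=\tfrac12\|\widehat F_A\|_{L^2}^2.$$
A *solution* is a connection with $\widehat F_A^+=0$. On an end, this is the downward gradient flow equation of $\mathrm{cs}+f_i$, or of $\mathrm{cs}$ if the end has no tube.

Fix a base point $o\in X$. Let $\mathcal B(X)$ be the space of connections that differ from $\theta$ by a form in $L^2_3$ with a small exponential weight, modulo the gauge transformations that are asymptotically constant on each end and equal to $1$ at $o$. This is a connected Hilbert manifold on which $V$ acts by conjugation. Holonomies around loops based at $o$ are smooth equivariant functions on it.

**Lemma 3.2.** *Every solution in $\mathcal B(X)$ satisfies*
$$\mathcal E(A)=\int_0^1\chi'(t)\sum_if_i(A_t)\,dt.$$

*Proof.* Since $\widehat F$ is anti-self-dual, $2\mathcal E=-\int\langle\widehat F\wedge\widehat F\rangle$. The term $\int\langle F\wedge F\rangle$ vanishes because $A-\theta$ decays. The perturbation has no $dt$-component, so its wedge square vanishes. The cross term gives
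$$\mathcal E=-\int\chi\,\frac d{dt}\sum_if_i(A_t)\,dt.$$
Now integrate by parts. ∎

### 3.3. Index, Compactness and Gluing

Assume that $\theta$ is a nondegenerate critical point on every end. We use three standard results. See [Don02, Chapters 3–5] and [DK90, Section 7.2], and see [KM11, Section 3] for the analysis of holonomy perturbations.

**(A1) Index.** The map $A\mapsto\widehat F^+_A$ is a smooth equivariant Fredholm section over $\mathcal B(X)$. Its linearization at $\theta$ has the form $D\otimes\mathbb R^3$, with
$$\operatorname{ind}D=-b^+(X)+\mathrm{sf}.$$
Here $\mathrm{sf}$ is the net number of eigenvalues of the Hessian of $\mathrm{cs}+\tau f_i$ at $\theta$, acting on real $1$-forms modulo exact ones, that pass from negative to positive as $\tau$ goes from $0$ to $1$. It is summed over the ends.

**(A2) Compactness.** Consider a sequence of solutions with $\mathcal E\le\mathcal E_0<2\pi^2$. A subsequence converges to a solution followed by a broken gradient trajectory on each end, with total energy at most $\mathcal E_0$. If all these trajectories are constant, the subsequence converges in $\mathcal B(X)$.

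**(A3) Gluing at the trivial connection.** Let a homology sphere $Y'$, disjoint from the tubes, split $X$ into $X_1\ni o$ and $X_2$. Complete both pieces by cylindrical ends, and frame connections on $X_2$ at the new end. If the neck is long, compact sets of regular solutions on the two pieces, asymptotic to $\theta$, glue to regular solutions on $X$. Every solution close to such a pair arises in this way exactly once.

In (A3), the frame at $o$ is carried to the neck by parallel transport, so the usual gluing parameter is absorbed by the framing on $X_2$. The theorem holds with finite-dimensional parameters, with holonomy constraints, and with compactly supported finite-rank perturbations.

## 4. Homology Balls, Extensions and Homology Cobordism

### 4.1. The Homology Ball and the Moduli Spaces

Take $G$ and $x$ from Proposition 2.4. Let $H=\natural^g(S^1\times B^3)$ and $M=\partial H$. Choose disjoint parametrized solid tori $T_1,\dots,T_g\subset M$ whose cores represent $r_1,\dots,r_g$.

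Fix a metric on $H$ with a product collar $[-1,1]\times M$, where $\{1\}\times M=\partial H$. Let $H_0$ be the closure of the complement of the collar. Choose $o\in H_0$ and embedded loops $\ell_1,\dots,\ell_g$ in $H_0$ which meet only at $o$ and represent $x_1,\dots,x_g$. None of these choices depends on $n$.

Let $\Delta$ be obtained from $H$ by attaching a $2$-handle along each $T_i$, with framing $+n$ relative to the circles $S^1\times z$. The presentation of $G$ is balanced and $G$ is perfect, so $\Delta$ is a homology ball. We have $\pi_1\Delta=G$, and $\pi_1\partial\Delta\to G$ is onto.

Let $Z$ be a closed $4$-manifold containing $\Delta$, with compatible orientation, such that $H^1(Z;\mathbb F)=0$. Remove the center of each $2$-handle to obtain $Z^\circ$. Each punctured handle is a copy of $[1,\infty)\times S^3$, in which $T_i\subset S^3$ is unknotted. With $S^3$ oriented to agree with $M$ along $T_i$, the circles $S^1\times z$ have pairwise linking number $-n$.

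Extend the metric of $H$ to any metric on $Z^\circ$ with cylindrical ends for which the sets $[-1,\infty)\times T_i$ are tubes. For $s\in[0,1]$, put
$$\mathcal X_s=\big\{(j,[A])\in J\times\mathcal B(Z^\circ):\operatorname{hol}_{\ell_i}(A)=x_i(s,j)\text{ for all }i\big\}/V.$$
The holonomy map $\mathcal B(Z^\circ)\to SU(2)^g$ is a submersion, so these spaces form a smooth family of manifolds over $B$. Let $\mathcal M_s\subset\mathcal X_s$ be the set of solutions.

### 4.2. The Ends

**Lemma 4.1.** *The following hold on each end of $Z^\circ$.*

1. *The connection $\theta$ is a nondegenerate critical point of $\mathrm{cs}+f$, and the end contributes $+1$ to $\mathrm{sf}$.*
2. *Every nonconstant gradient trajectory from a critical point to $\theta$ has energy greater than $\frac1{2n}$.*

*Proof.* Choose a $1$-form $\eta_0$ on $S^3$ with $d\eta_0=\nu$. Its integral over each circle $S^1\times z$ is the linking number $-n$. Hence $\int\eta_0\wedge d\eta_0=-n$.

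(1) For a real $1$-form $\eta$, put $\beta(z)=\int_{S^1\times z}\eta$. The form $\eta$ is in the kernel of the Hessian of $\mathrm{cs}+\tau f$ exactly when
$$d\eta+\frac{2\tau}n\,\beta\,\nu=0.$$
By Stokes' theorem, $\beta$ is then constant. So $\eta=-\frac{2\tau}n\beta\eta_0$ modulo exact forms, and integrating over a circle gives $\beta=2\tau\beta$.

The kernel is therefore zero unless $\tau=\frac12$, where it is spanned by $\eta_0$. The crossing is positive, because the Hessian of $f$ is positive on $\eta_0$.

(2) At a critical point, $F_A=-*\nabla f$. This form vanishes outside $T$, and its contraction with the $S^1$-direction vanishes. So the holonomy around the circles is a parallel section over $T$. If it is central, then $\nabla f=0$, so $A$ is flat and hence trivial.

Otherwise $A$ is abelian on $T$, with curvature a constant multiple of $\mathbf i\nu$. The reduction extends over the complementary solid torus, where $A$ is flat. Thus $A$ is gauge equivalent to $-\frac\beta n\mathbf i\eta_0$ for some $\beta\in\mathbb R$. Along this line of connections,
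$$\mathrm{cs}+f=\frac1n\Big(2-2\cos\beta-\frac{\beta^2}2\Big).$$
Criticality forces $\beta=2\sin\beta$. The only nonzero solutions are the two points where the bracket attains its maximum $c$. Evaluating at $\beta=\pi/2$ gives $\frac12<2-\frac{\pi^2}8\le c\le4$.

The energy of a nonconstant trajectory ending at $\theta$ is positive and congruent to $0$ or $c/n$ modulo $2\pi^2$. It is therefore at least $c/n$. ∎

### 4.3. The Energy Estimate

**Lemma 4.2.** *There is an $n_0$, independent of $Z$ and of the extension of the metric, such that for $n\ge n_0$ every $(j,A)\in\mathcal M_s$ satisfies*
$$\mathcal E(A)\le\frac4n\sum_i|r_i(x(s,j))-1|^2\le\frac1{2n}.$$
*For $s=1$, the connection $A$ is flat.*

*Proof.* Below, $C$ denotes constants that depend only on the data fixed on $H$.

By Lemma 3.2, $\mathcal E\le4g/n$. The connection is anti-self-dual on a fixed neighborhood of $H_0$. For large $n$, the interior estimate for instantons of small energy [DK90, Section 4.4] gives $|F_A|\le C\sqrt{\mathcal E}$ on $H_0$.

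The loop $\{-1\}\times S^1\times z$ in the $i$-th tube is freely homotopic in $H_0$ to $r_i(\ell_1,\dots,\ell_g)$, by a homotopy of area at most $C$. Up to conjugation, holonomy changes along a homotopy by at most the integral of the norm of the curvature over it. Also $\iota_{\partial_t}F_A=\iota_{\partial_t}\widehat F_A$. So for $t\in[0,1]$,
$$\big|\operatorname{hol}_{\{t\}\times S^1\times z}(A)-1\big|\le|r_i(x(s,j))-1|+C\sqrt{\mathcal E}+C\int_{[-1,1]\times S^1\times z}|\widehat F_A|.$$
Square this, integrate against $\nu$, and use the Cauchy–Schwarz inequality. We obtain
$$nf_i(A_t)\le2|r_i(x(s,j))-1|^2+C\mathcal E.$$
Lemma 3.2 now gives
$$n\mathcal E\le2\sum_i|r_i(x(s,j))-1|^2+C\mathcal E.$$
For $n\ge2C$ this is the first inequality. The second is Proposition 2.4(3).

If $s=1$, then $\mathcal E=0$, so $\widehat F_A=0$. In particular $\iota_{\partial_t}F_A=0$, so $f_i(A_t)$ does not depend on $t$. By Lemma 3.2 it is zero. Thus $A_t$ minimizes $f_i$, so $\nabla f_i(A_t)=0$ and $F_A=0$. ∎

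From now on we fix $n\ge n_0$.

**Lemma 4.3.** *The space $\bigcup_{s\in[0,1]}\{s\}\times\mathcal M_s$ is compact.*

*Proof.* Apply (A2) with $\mathcal E_0=\frac1{2n}$. If a nonconstant trajectory occurred on some end, the last such trajectory would end at $\theta$. This contradicts Lemma 4.1(2). The holonomy constraints are closed, and $[0,1]\times J$ is compact. ∎

### 4.4. The Extension Theorem

**Theorem 4.4.** *Let $Z\supset\Delta$ be a closed $4$-manifold with $H^1(Z;\mathbb F)=0$. Then*
$$\mathcal M_1=\big\{(j,\rho)\in J\times\operatorname{Hom}(\pi_1Z,SU(2)):\rho|_{\pi_1\Delta}=\rho_j\big\}/V,$$
*and $e(\mathcal M_1)=w^{b^+(Z)}$.*

*Proof.* Solutions in $\mathcal M_1$ are flat by Lemma 4.2. Conversely, every flat connection is a solution, since the circles in the tubes are null-homotopic in $Z^\circ$. This gives the description of $\mathcal M_1$.

By Lemma 4.3, $e(\mathcal M_1)=e(\mathcal M_0)$. At $s=0$ we have $\mathcal X_0=J\times_V\mathcal Y$, where $\mathcal Y\subset\mathcal B(Z^\circ)$ is defined by $\operatorname{hol}_{\ell_i}=1$ for all $i$.

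All holonomies of a $V$-fixed point commute with $\mathbf i$ and $\mathbf j$, so they equal $\pm1$. Since $H^1(Z;\mathbb F)=0$, the only fixed point is $\theta$.

By (A1) and Lemma 4.1(1), the operator $D$ has index $g-b^+(Z)$. Passing to $\mathcal Y$ imposes $g$ independent linear conditions on its domain, which leaves index $-b^+(Z)$. Lemma 3.1 gives $e(\mathcal M_0)=w^{b^+(Z)}$. ∎

### 4.5. The Homology Spheres

Fix $j_0\in J$. Since $\pi_1\partial\Delta\to G$ is onto, there is a knot $K\subset\partial\Delta$ with $\rho_{j_0}(K)\ne1$. Attach a $(-1)$-framed $2$-handle to $\Delta$ along $K$. The result $P$ is negative definite, with $H_1(P;\mathbb Z)=0$ and $b_2(P)=1$. Its boundary is a homology sphere $Y$.

**Proposition 4.5.** *If $Y'$ is homology cobordant to $Y$, then $\operatorname{lev}(\pi_1Y')\ge k$.*

*Proof.* Let $W$ be a homology cobordism from $Y$ to $Y'$. Put
$$Z_1=P\cup_YW,\qquad Z_2=-Z_1,\qquad Z=Z_1\cup_{Y'}Z_2.$$
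Then $H_1(Z;\mathbb Z)=0$ and $b^+(Z)=1$. We use the copy of $\Delta$ in $Z_1$, and a metric with a long neck along $Y'$.

The trivial representation of $\pi_1Y'$ is isolated. So $\mathcal M_1$ is a disjoint union of compact open sets $\mathcal M'$ and $\mathcal M''$, on which $\rho|_{\pi_1Y'}$ is nontrivial and trivial respectively. Theorem 4.4 gives
$$e(\mathcal M')+e(\mathcal M'')=w.\tag{4.1}$$

We claim that $e(\mathcal M'')=0$. Complete the two sides of $Y'$ in $Z^\circ$ by cylindrical ends. Let $\mathcal N_1$ and $\mathcal N_2$ be their spaces of solutions asymptotic to $\theta$, framed as in (A3) and formed over $B$ as in Section 4.1. The first side carries the tubes and the holonomy constraints for $s=1$. The second side carries neither.

Lemma 3.2 and the proof of Lemma 4.2 apply to these manifolds. So both spaces consist of flat connections and are compact, and
$$\mathcal M''=\mathcal N_1\times_B\mathcal N_2.$$

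Choose small, compactly supported, finite-rank perturbations on the two sides that make $\mathcal N_1$ and $\mathcal N_2$ regular and transverse over $B$. Use the same perturbations on $Z^\circ$. The solutions then have small energy, uniformly in the length of the neck, and this remains true as the perturbations are scaled to zero. So the solutions that are close to $\theta$ on the neck stay separated from the others, and they compute $e(\mathcal M'')$. By (A3), they form the transverse fiber product of the two perturbed spaces. Hence
$$e(\mathcal M'')=e(\mathcal N_1)\,e(\mathcal N_2).$$

Since $b^+(Z_1)=0$, the index count in Theorem 4.4 shows that $e(\mathcal N_1)$ has degree zero. The fiber of $\mathcal N_1$ over $[j_0]$ is empty, because $K$ is null-homotopic in $Z_1$ while $\rho_{j_0}(K)\ne1$. By (E2), $e(\mathcal N_1)=0$. This proves the claim.

Now (4.1) reads $e(\mathcal M')=w$. Let $L=\operatorname{lev}(\pi_1Y')$. Restricting representations to $\pi_1Y'$ and applying the map in Definition 2.1 gives a nowhere zero section of $\pi^*E^{\oplus L}$ over $\mathcal M'$. By (E1), $w^{L+1}=0$. By (2.1), $L\ge k$. ∎

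We can now prove the theorems of the introduction.

*Proof of Theorem 1.2.* Let $Y_N$ be the manifold $Y$ constructed with $k=N+1$, and let $Y'$ be homology cobordant to it. If every prime summand of $Y'$ had weight at most $N$, then Lemma 2.2 would give $\operatorname{lev}(\pi_1Y')\le N$. This contradicts Proposition 4.5.

Let $\Lambda_N\subset\Theta^3_{\mathbb Z}$ be the set of classes that have a representative whose group has level at most $N$. Reversing orientation does not change the fundamental group, so $\Lambda_N$ is a subgroup by Lemma 2.2(2). It contains $\Theta_N$ by Lemma 2.2(1) and (3). It does not contain $[Y_N]$ by Proposition 4.5.

Thus $\Theta^3_{\mathbb Z}$ is the increasing union of the proper subgroups $\Lambda_{N'}$. The subgroup $\Theta_N$, together with any finite set of classes, lies in one of them. So $\Theta^3_{\mathbb Z}/\Theta_N$ is not finitely generated. ∎

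*Proof of Theorem 1.3.* Take $G$ from Proposition 2.4 with $k=N$. The map $j\mapsto\rho_j$ is a $V$-equivariant map $J\to R^*(G)$. If $\operatorname{wt}(G)\le N$, then Lemma 2.2(1) gives a nowhere zero section of $E^{\oplus N}$ over $B$. This contradicts (2.1). ∎
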